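\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\Delta}
\newcommand{\vv}{\mathbf v}
\newcommand{\Iw}{\mathcal I}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eb}{\hfill q.e.d.\medskip}

\begin{document}

\title{Harnack property and global action-angle variables for
characteristic systems on totally positive loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be any simple Lie group. We prove that the generalized minors of a
totally nonnegative loop in $G$ have only real zeros, and that its spectral
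curve has the Harnack property. The areas of the spectral gaps are action
variables for the characteristic Hamiltonian systems on the loop group. For
every pair of straight elements of the affine Weyl group they identify each
totally positive symplectic leaf, globally and real analytically, with a
system of harmonic oscillators. This carries the Kenyon--Okounkov spectral
theory of periodic dimers from type $A$ to all Lie types.
\end{abstract}

\tableofcontents

\section{Introduction}

The open Toda lattice was solved by Moser \cite{Mo}, and for every root system
by Kostant \cite{Ko}. Their solution is global: eigenvalues and norming
constants of the Lax matrix are coordinates on the whole phase space.
Semenov-Tian-Shansky \cite{STS} carried the underlying factorization method
over to Poisson Lie groups. There the phase space is a symplectic leaf and the
Hamiltonians are class functions. Reshetikhin \cite{R} called such systems
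characteristic and proved their degenerate integrability for simple groups
with the standard Poisson structure. He noted that on the totally positive
Coxeter--Toda leaves of \cite{HKKR} the action-angle variables are global, and
asked what happens on other leaves.

For a finite dimensional group the motion is a scattering process. When both
Weyl group elements have full support, a short argument given in the Appendix
answers the question affirmatively. The problem is much harder for loop
groups, which produce the periodic lattices and spin chains. The invariant
tori are now compact and degenerate in many ways, and one has to control all
degenerations at once. For the Korteweg--de Vries equation and the periodic
Toda lattice this is achieved by global Birkhoff coordinates \cite{KP,HK}.
Their construction rests on the band structure of a self-adjoint second order
operator \cite{MO,FMcL}.

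In type $A$ self-adjointness can be replaced by positivity. Kenyon, Okounkov
and Sheffield \cite{KOS} proved that the spectral curve of a periodic
bipartite dimer model is a Harnack curve. Kenyon and Okounkov \cite{KO} showed
that the isospectral sets are real tori, with one circle for each hole in the
amoeba of the curve, and that the areas of the holes can be prescribed
arbitrarily. Goncharov and Kenyon \cite{GK} turned dimer models into
integrable systems, and Fock and Marshakov \cite{FM} identified these with
characteristic systems on loop groups of type $A$. Total positivity in such
loop groups, which goes back to \cite{ASW}, was developed in \cite{LP}. For
other types Williams \cite{W1} proved algebraic integrability on Coxeter
cells. The real theory just described relies on determinants of planar graphs,
and we know of no version of it for a general simple group.

In this paper we construct this theory for every simple $G$. Let $g(z)$ be a
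totally nonnegative polynomial loop in $G$.

\begin{itemize}
\item All generalized minors of $g(z)$ have only real zeros. The zeros of the
minors of the $k$-th fundamental representation lie on one half-line, and this
half-line alternates along the Dynkin diagram (Theorem \ref{zeros}).

\item If the spectrum of $g(z)$ is not constant, then for nonreal $z$ no root
takes a value of modulus one on the eigenvalues of $g(z)$ (Theorem
\ref{harnack}). This is the Harnack property. It attaches to each node of the
Dynkin diagram a system of bands and gaps.

\item The areas of the gaps are real analytic functions of $g$. They generate
an effective Hamiltonian torus action on every totally positive symplectic
leaf with nonconstant spectrum (Theorem \ref{torus}).

\item If the leaf is labelled by two straight elements of the affine Weyl
group, it has global real analytic canonical coordinates $p_j,q_j$, and the
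normalized areas are $(p_j^2+q_j^2)/2$ (Theorem \ref{main}).
\end{itemize}

The last statement is our main result. It covers all pairs of Coxeter
elements, which give the periodic relativistic Toda lattices of all untwisted
types, and all pairs of translations, which give systems with arbitrarily many
degrees of freedom.

The proof uses neither dimers nor Jacobians. Real-rootedness comes from an
interlacing argument which passes from one Weyl chamber to the next. It is
related in spirit to the theory of Nikishin systems \cite{FL}, where
neighbouring measures also have disjoint supports. The formula for the actions
is the natural extension of those in \cite{FMcL,KO}. Periodicity of their
flows comes from a factorization problem on circles surrounding the gaps.

\section{Characteristic Hamiltonian systems on loop groups}

\subsection{Generalized minors}

Let $G$ be a simply connected simple complex Lie group of rank $r$ with Lie
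algebra $\g$, Cartan subgroup $H$, Borel subgroups $B^\pm=HN^\pm$ and Weyl
group $W$. Fix Chevalley generators $e_i,f_i$, $1\le i\le r$. They define the
split real form. We write
\[
a_{lk}=\langle\alpha_k,\alpha_l^\vee\rangle,\qquad
\alpha_k=\sum_l a_{lk}\,\omega_l ,
\]
and $l\sim k$ if $a_{lk}<0$. All entries of the inverse Cartan matrix are
positive. A positive multiple $(\cdot,\cdot)$ of the Killing form identifies
the Cartan subalgebra with its dual.

Put $x_i(t)=\exp te_i$, $y_i(t)=\exp tf_i$ and
$\bar s_i=x_i(-1)y_i(1)x_i(-1)$, and define $\bar w$ by a reduced word for
$w$. Then $\bar s_l^{\,2}=\alpha_l^\vee(-1)$ and
\begin{equation}\label{tits}
\overline{ws_l}=\bar w\,\bar s_l^{\,\eta(w,l)},
\end{equation}
where $\eta(w,l)=\pm1$ is the sign of the root $w\alpha_l$. Let $V_k$ be the
fundamental representation with highest vector $\vv_{\omega_k}$. The vector
$\vv_{w\omega_k}=\bar w\vv_{\omega_k}$ depends only on the weight $w\omega_k$.
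For $\gamma,\delta\in W\omega_k$ the generalized minor
$\D_{\gamma,\delta}(x)$ is the coefficient of $\vv_\gamma$ in $x\vv_\delta$
\cite{FZ}. We abbreviate $\D_\gamma=\D_{\gamma,\omega_k}$.

\subsection{Totally positive cells}

Let $\theta$ be the highest root. Choose $w_1\in W$ and a node $k_1$ with
$w_1\alpha_{k_1}=\theta$, and put
\[
e_\theta=\Ad_{\bar w_1}e_{k_1},\quad f_\theta=\Ad_{\bar w_1}f_{k_1},\quad
e_0=zf_\theta,\quad f_0=z^{-1}e_\theta,\quad \alpha_0=-\theta .
\]
This defines $x_0(t)$ and $y_0(t)$ in the loop group $L=G(\C[z,z^{-1}])$.
Define signs $\epsilon_k$ and variables $\zeta_k$, $1\le k\le r$, by
\[
\epsilon_{k_1}=1,\qquad \epsilon_l=-\epsilon_k\ \mbox{ for } l\sim k,\qquad
\zeta_k=\epsilon_kz .
\]

\begin{defin}
The monoid $L_{\ge0}$ of totally nonnegative loops is generated by the
identity component $H_{>0}$ of $H(\R)$ and by $x_i(t),y_i(t)$ with $t\ge0$ and
$0\le i\le r$.
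\end{defin}

Let $\Iw^+\subset G(\C[[z]])$ and $\Iw^-\subset G(\C[[z^{-1}]])$ be the
Iwahori subgroups given by $b(0)\in B^+$ and $b(\infty)\in B^-$. For $u,v$ in
the affine Weyl group, the double Bruhat cell $L^{u,v}$ consists of the loops
which lie in $\Iw^+u\Iw^+$ and in $\Iw^-v\Iw^-$. We use the following standard
facts \cite{L1,L2,W1,W2}. If $u=s_{i_1}\cdots s_{i_p}$ and
$v=s_{j_1}\cdots s_{j_q}$ are reduced, then
\begin{equation}\label{param}
g=h\,y_{i_1}(t_1)\cdots y_{i_p}(t_p)\,x_{j_1}(t_{p+1})\cdots x_{j_q}(t_{p+q})
\end{equation}
defines an open embedding of $H\times(\C^*)^{p+q}$ into $L^{u,v}$. The image
$L^{u,v}_{>0}$ of $H_{>0}\times\R_{>0}^{p+q}$ does not depend on the reduced
words. These positive cells partition $L_{\ge0}$, and the product of two of
them is contained in a third.

For $u,v\in W$ the loops are constant and we write $G^{u,v}_{>0}$. Let
$G_{\ge0}$ be the union of these cells, let $G_{>0}=G^{w_0,w_0}_{>0}$, and let
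$N^\pm_{>0}$ be the top cells in $N^\pm$. We need two facts about them
\cite{L1,BZ,FZ}.
\begin{itemize}
\item[(P1)] $G_{>0}$ is open in $G(\R)$, has $1$ in its closure, and is a
two-sided ideal of $G_{\ge0}$. All generalized minors are positive on it.
\item[(P2)] Call a flag $xB^+$ {\em positive} if for every $k$ the numbers
$\D_\gamma(x)$, $\gamma\in W\omega_k$, are nonzero and have positive ratios.
The set of positive flags is $G_{>0}B^+=N^-_{>0}B^+=N^+_{>0}w_0B^+$.
\end{itemize}
In particular $G_{\ge0}$ preserves positive flags, and $x\bar wB^+$ is
positive for $x\in G_{>0}$ and any $w\in W$.

\subsection{Symplectic leaves}

Write $\xi=\xi_-+\xi_0+\xi_+$ for the triangular decomposition of $\xi\in\g$.
The standard Poisson Lie structure on $L$ is given by the trigonometric
$r$-matrix
\[
R(z,z')\xi=\frac12\,\frac{z+z'}{z-z'}\,\xi-\frac12(\xi_+-\xi_-).
\]
Note that
\begin{equation}\label{Rends}
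R(0,z')\xi=-\xi_+-\tfrac12\xi_0,\qquad R(\infty,z')\xi=\xi_-+\tfrac12\xi_0 .
\end{equation}
For a function $f$ on $G$ let $\nabla f$ and $\nabla'f$ be its gradients with
respect to left and right multiplication. The Hamiltonian vector field of
$g\mapsto f(g(z'))$ is
\begin{equation}\label{ham}
\dot g(z)=\big(R(z,z')\nabla f\big)\,g(z)-g(z)\,\big(R(z,z')\nabla'f\big).
\end{equation}
The cells $L^{u,v}$ are Poisson subvarieties, and the logarithms of the
parameters in (\ref{param}) have constant real brackets \cite{W1,W2}.

In these coordinates conjugation by $H_{>0}$ acts by translations. So
\[
X^{u,v}=L^{u,v}_{>0}/\Ad_{H_{>0}}
\]
is a real vector space with a constant Poisson tensor, and its symplectic
leaves are affine subspaces. The {\em spectrum} of a loop $g$ is the
collection of characteristic polynomials of $g(z)$ in all $V_k$, for all $z$.

\begin{defin}
A totally positive characteristic system is a Hamiltonian system on a
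symplectic leaf of $X^{u,v}$ whose Hamiltonian depends only on the spectrum.
\end{defin}

\section{Zeros of generalized minors}

\subsection{Signs}

\begin{lemma}\label{signs}
If $\gamma\in W\omega_k$ and $n=\langle\gamma,\theta^\vee\rangle>0$, then
\[
\frac{e_0^n}{n!}\,\vv_\gamma=\zeta_k^{\,n}\,\vv_{s_\theta\gamma},\qquad
\frac{f_0^n}{n!}\,\vv_{s_\theta\gamma}=\zeta_k^{-n}\,\vv_\gamma .
\]
\end{lemma}

\pf Put $n_\theta=\bar w_1\bar s_{k_1}\bar w_1^{-1}$. We claim that whenever
$\beta=w^{-1}\theta$ is a positive root,
\begin{equation}\label{cw}
n_\theta\bar w=\overline{s_\theta w}\;c,\qquad
c=\prod_k\alpha_k^\vee(\epsilon_k)^{\langle\omega_k,\beta^\vee\rangle}.
\end{equation}
This holds for $w=w_1$. The chambers on one side of a wall are connected by
galleries, so it suffices to pass from $w$ to $ws_l$ when $\beta\ne\alpha_l$.

The number
$p=\langle\alpha_l,\beta^\vee\rangle=\langle w\alpha_l,\theta^\vee\rangle$ is
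$0$ or $\pm1$, and $s_\theta$ changes the sign of $w\alpha_l$ exactly when
$p\ne0$. By (\ref{tits}), $c$ is replaced by
\[
s_l(c)\,\alpha_l^\vee(-1)^p=c\;\alpha_l^\vee\big((-1)^pc^{-\alpha_l}\big).
\]
Since $a_{ll}$ is even and all neighbours of $l$ have sign $-\epsilon_l$, we
have $c^{\alpha_l}=(-\epsilon_l)^p$. So $c$ is multiplied by
$\alpha_l^\vee(\epsilon_l)^p$. This agrees with
$s_l\beta^\vee=\beta^\vee-p\alpha_l^\vee$ and proves (\ref{cw}).

If $\gamma=w\omega_k$ and $n>0$, then $\beta>0$, and (\ref{cw}) gives
$n_\theta\vv_\gamma=\epsilon_k^n\vv_{s_\theta\gamma}$. As
$e_\theta\vv_\gamma=0$, the left side is $f_\theta^n\vv_\gamma/n!$. This is
the first formula. The second follows by $\mathfrak{sl}_2$-theory. \eb

\subsection{Interlacing}

Let $g$ be a real loop such that none of the Laurent polynomials
$\D_\gamma=\D_\gamma(g(z))$ is zero. Put
\[
m_{w,k}=\frac{\D_{s_k\omega_k}(\bar w^{-1}g)}{\D_{\omega_k}(\bar w^{-1}g)}
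=\eta(w,k)\,\frac{\D_{ws_k\omega_k}}{\D_{w\omega_k}} .
\]
We regard $m_{w,k}$ as a function of $\zeta_k$. Clearly
$m_{ws_k,k}=-1/m_{w,k}$. Consider two conditions.

\begin{itemize}
\item[$(R_w)$] For every $k$, all zeros of $\D_{w\omega_k}$ in $\C^*$ are
simple and satisfy $\zeta_k<0$, and $m_{w,k}$ has a negative residue at each
of them.
\item[$(E)$] Whenever $w\alpha_k>0$, at each of the points $0$ and $\infty$
the leading term of $m_{w,k}$ is $c$ or $c\,\zeta_k$ with some $c>0$.
\end{itemize}

\begin{lemma}\label{step}
Assume $(E)$, and assume $(R_w)$ for one $w$. Then $(R_w)$ holds for all $w$,
and for each $k$ the $\D_\gamma$, $\gamma\in W\omega_k$, have one common sign
on $\zeta_k>0$.
\end{lemma}

\pf Assume $(R_w)$, fix $l$, and write $\zeta=\zeta_l$, $\eta=\eta(w,l)$. By
$(E)$ and $(R_w)$ the partial fraction expansion of $m_{w,l}$ is
\[
c_0+c_1\zeta+\sum_i\frac{b_i\zeta}{\zeta+\tau_i}\quad(\eta=1),\qquad
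-c_0-\frac{c_1}{\zeta}-\sum_i\frac{b_i}{\zeta+\tau_i}\quad(\eta=-1),
\]
with $c_0,c_1\ge0$ and $b_i,\tau_i>0$. Hence
\begin{equation}\label{mpos}
\eta\,m_{w,l}>0\quad\mbox{for }\zeta_l>0 .
\end{equation}
Moreover, unless it is constant, $m_{w,l}$ preserves the upper half-plane and
has positive derivative on the real axis. So its zeros in $\C^*$ are simple
and negative, and $-1/m_{w,l}$ has negative residues there. These zeros are
exactly those of $\D_{ws_l\omega_l}$. This is the part of $(R_{ws_l})$ which
concerns the node $l$.

Let $k\ne l$. Then $\D_{ws_l\omega_k}=\D_{w\omega_k}$, and only the residues
have to be checked. Let $z_0$ be a zero of this polynomial. Write
$x=\bar w^{-1}g(z_0)\in n\bar yB^+$ with $n\in N^-$ and $y\in W$. For
$k'\sim k$ we have $\zeta_{k'}>0$ at $z_0$, so $\D_{\omega_{k'}}(x)\ne0$ and
$y$ fixes $\omega_{k'}$. Thus $y$ involves no reflection adjacent to $s_k$.
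Since $y$ does not fix $\omega_k$, we get $y\omega_k=s_k\omega_k$, and
$x\vv_{\omega_k}$ is a multiple of $n\vv_{s_k\omega_k}$.

Put $q=-a_{lk}$. Then
$\bar s_l^{\,\eta}\vv_{s_k\omega_k}=\eta^qf_l^q\vv_{s_k\omega_k}/q!$. The
coefficient of this vector in $n\vv_{s_k\omega_k}$ is $(\eta\chi)^q$, where
$\chi$ is the coefficient of $f_l$ in $\log n$. If $q>0$, then
$x\vv_{\omega_l}$ is a multiple of $n\vv_{\omega_l}$, so $\chi=m_{w,l}(z_0)$.
Therefore the residues of $m_{ws_l,k}$ and $m_{w,k}$ at $z_0$ are equal if
$q=0$, and have ratio $(\eta\,m_{w,l}(z_0))^q$ if $q>0$. This ratio is
positive by (\ref{mpos}).

So $(R_w)$ implies $(R_{ws_l})$. The last assertion follows from
(\ref{mpos}). \eb

\subsection{Real-rootedness}

Let $\mathcal P$ be the set of real loops $g$ with the following properties:
the limits of the flag $g(z)B^+$ at $z=0$ and $z=\infty$ are positive, $(R_w)$
holds for all $w$, and $\D_\gamma>0$ on $\zeta_k>0$ for all
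$\gamma\in W\omega_k$. The first property implies $(E)$. Clearly
$G_{>0}\subset\mathcal P$.

\begin{lemma}\label{stable}
Let $g\in\mathcal P$. Then $G_{\ge0}\,g\subset\mathcal P$. If $t>0$, then
$x\,x_0(t)g$ and $x\,y_0(t)g$ belong to $\mathcal P$ for all $x\in G_{>0}$
sufficiently close to $1$.
\end{lemma}

\pf Left multiplication by a loop in $N^-$ fixes $\D_{\omega_k}$ and adds a
Laurent polynomial to $m_{e,k}$. So it preserves $(R_e)$. In the same way a
loop in $N^+$ preserves $\D_{w_0\omega_k}$ and $(R_{w_0})$, while $H_{>0}$
rescales all minors by positive numbers. The first assertion now follows from
Lemma \ref{step}, applied after each generator of $G_{\ge0}$.

Let $g'=x_0(t)g$. It satisfies $(R_e)$ and has the same limit flag at $0$ as
$g$. At infinity $g(z)\vv_{\omega_k}=\zeta_k^d(\mathbf u+o(1))$, where all
extremal coordinates of the vector $\mathbf u$ are positive. For
$\gamma\in W\omega_k$ put
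$n(\gamma)=\max(0,-\langle\gamma,\theta^\vee\rangle)$. This is the largest $n$
for which $\gamma+n\theta$ is a weight of $V_k$. By Lemma \ref{signs}, the
leading term of $\D_\gamma(g')$ at infinity is a positive multiple of
$\zeta_k^{d+n(\gamma)}$.

Let $\gamma=w\omega_k$ and $\beta=w\alpha_k>0$, so that
$ws_k\omega_k=\gamma-\beta$. If $\beta\ne\theta$, then
$\langle\beta,\theta^\vee\rangle\in\{0,1\}$. If $\beta=\theta$, then
$\langle\gamma,\theta^\vee\rangle=1$. In both cases
$n(\gamma-\beta)-n(\gamma)\in\{0,1\}$. So $g'$ satisfies $(E)$. By Lemma
\ref{step} it satisfies $(R_{w_0})$, and $\D_{w_0\omega_k}(g')>0$ on
$\zeta_k>0$.

The number $n(w_0\omega_k)=\langle\omega_k,\theta^\vee\rangle$ is the degree
of $x_0(t)$ in $V_k$. Hence $\D_{w_0\omega_k}(g')$ has the same highest and
lowest degrees as the whole vector $g'(z)\vv_{\omega_k}$. When $g'$ is
multiplied by a real $x$ close to $1$, no zeros can therefore arrive from $0$
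or $\infty$, and the simple real zeros stay real. So $xg'$ satisfies
$(R_{w_0})$.

It remains to check the limit flags of $xg'$ for $x\in G_{>0}$. At $0$ this is
clear. Near infinity $g(z)B^+=n(z)B^+$ with $n(z)\in N^-$ and
$n(\infty)\in N^-_{>0}$. Since $f_\theta$ commutes with $N^-$,
\[
xg'(z)B^+=x\,n(z)\exp(tzf_\theta)B^+\ \longrightarrow\ x\,n(\infty)s_\theta B^+ .
\]
This flag is positive by (P1) and (P2). Lemma \ref{step} gives
$xg'\in\mathcal P$.

For $y_0(t)g$ exchange $0$ with $\infty$, $N^-$ with $N^+$, and $(R_e)$ with
$(R_{w_0})$. The order of $\D_\gamma$ at $0$ now drops by
$\max(0,\langle\gamma,\theta^\vee\rangle)$, which again gives $(E)$. For the
limit flag one uses the description $N^+_{>0}w_0B^+$ in (P2). \eb

\begin{theorem}\label{zeros}
Let $g\in L_{\ge0}$ and $\gamma,\delta\in W\omega_k$. Then
\[
\D_{\gamma,\delta}(g(z))=c\,\zeta_k^{\,d}\prod_i(\zeta_k+\tau_i),\qquad
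c\ge0,\quad d\in\Z,\quad\tau_i>0 .
\]
\end{theorem}

\pf Among Laurent polynomials of bounded degrees, those of this form are a
closed set. Write $g$ as a product of generators. Insert elements of $G_{>0}$
close to $1$ at the right end and to the left of each factor $x_0$ or $y_0$.
By Lemma \ref{stable} this exhibits $g$ as a limit of elements of
$\mathcal P$, which proves the case $\delta=\omega_k$. Every $\vv_\delta$ is a
limit of positive multiples of vectors
$y_{i_1}(t_1)\cdots y_{i_p}(t_p)\vv_{\omega_k}$ with all $i_a\ge1$ and
$t_a>0$. The general case follows. \eb

\section{The spectrum of a totally nonnegative loop}

\subsection{The Harnack property}

The semisimple part of $g(z)$ is conjugate to some $a\in H$ with
$|a^{\alpha_k}|\ge1$ for all $k$. Put
\[
U_k(z)=\log|a^{\omega_k}|,\qquad
\phi_k(z)=\log|a^{\alpha_k}|=\sum_la_{lk}U_l(z)\ge0 .
\]
The function $U_k$ is the logarithm of the spectral radius of $g(z)$ in $V_k$,
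so it is continuous and subharmonic on $\C^*$. Puiseux expansions of the
eigenvalues give, for some $\varepsilon>0$,
\begin{equation}\label{slopes}
U_k(z)=\pm d_k^\pm\log|z|+c_k^\pm+O(|z|^{\mp\varepsilon})
\qquad\mbox{as } z^{\pm1}\to\infty .
\end{equation}
We call the rational numbers $d_k^\pm$ the {\em slopes} of $g$. Since
$\phi_k\ge0$, we have $\sum_la_{lk}d^\pm_l\ge0$. So for each sign the slopes
are either all zero or all positive. If they vanish for both signs, the
spectrum does not depend on $z$. Thus a loop with nonconstant spectrum has
$d_k^++d_k^->0$ for all $k$.

Let $D_k$ be the set of $z$ with $\zeta_k\notin(-\infty,0]$.

\begin{theorem}\label{harnack}
Let $g\in L_{\ge0}$ have nonconstant spectrum. Then $\phi_k>0$ on $D_k$. That
is, for $z\in D_k$ the operator $g(z)$ in $V_k$ has a simple eigenvalue
$\lambda_k(z)$ which exceeds all others in modulus. It is positive for
$\zeta_k>0$. In particular, for nonreal $z$ the element $g(z)$ is regular
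semisimple, and $|a^\alpha|\ne1$ for every root $\alpha$.
\end{theorem}

\pf We first show that $U_k$ is harmonic on $D_k$. Fix a compact set
$\Omega\subset G_{>0}$ with nonempty interior. It is Zariski dense in $G$, and
$V_k$ is irreducible. By compactness, for every $p$ there is $C_p>0$ with the
following property. For any $A_1,\dots,A_p\in\mathrm{End}\,V_k$ one can find
$x,x'\in\Omega$ such that $|\D_{\omega_k}(xA_ix')|\ge C_p\|A_i\|$ for all $i$.

Let $z_1,z_2,\dots$ be dense in $D_k$, and apply this to $A_i=g(z_i)^n$. By
the spectral radius formula, for large $n$ the function
\[
\frac1n\log|\D_{\omega_k}(x\,g(z)^nx')|
\]
differs from $U_k$ by less than $1/p$ at $z_1,\dots,z_p$. By Theorem
\ref{zeros} these functions are harmonic on $D_k$, and they are locally
uniformly bounded above. As $p\to\infty$ a subsequence converges to a harmonic
function, which equals $U_k$ by continuity.

Now $\phi_k=2U_k-\sum_{l\sim k}|a_{lk}|U_l$ is superharmonic and nonnegative
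on the connected set $D_k$. So it is positive or identically zero. In the
second case $2U_k=\sum_{l\sim k}|a_{lk}|U_l$ on $\C^*$. The right side is
harmonic on $-D_k$, so $U_k$ is harmonic on $\C^*$. Its mean over circles is
then affine in $\log|z|$, which contradicts $d_k^++d_k^->0$.

All weights of $V_k$ other than $\omega_k$ are $\le\omega_k-\alpha_k$, so
$\phi_k>0$ gives the dominant eigenvalue. For $\zeta_k>0$ it is real. For
generic $x,x'\in\Omega$ the nonnegative numbers $\D_{\omega_k}(xg^nx')$ are
asymptotic to a nonzero multiple of $\lambda_k^n$. Hence $\lambda_k>0$. \eb

\subsection{Bands and gaps}\label{bands}

Keep the assumptions of Theorem \ref{harnack}, fix $k$ and write
$\zeta=\zeta_k$. Normalize each $\log\lambda_l$ on $D_l$ to be real for
$\zeta_l>0$.

Every weight of $V_k$ other than $\omega_k$ and $\omega_k-\alpha_k$ is
$\le\omega_k-\alpha_k-\alpha_l$ for some $l\sim k$. On $-D_k$, which contains
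the half-line $\zeta<0$, the two largest eigenvalues are therefore separated
in modulus from the others. They define an invariant plane
$\Pi_k(z)\subset V_k$, holomorphic in $z$ and real for $\zeta<0$. The
determinant of $g(z)$ on it is $\mu_k=\prod_{l\sim k}\lambda_l^{|a_{lk}|}$,
which is positive for $\zeta<0$. Put
\[
T_k(z)=\mu_k^{-1/2}g(z)|_{\Pi_k(z)},\qquad F_k=\mathrm{tr}\,T_k .
\]
Then $\det T_k=1$. By Theorem \ref{harnack}, $F_k$ takes values in $[-2,2]$
only on the half-line $\zeta<0$. So it behaves like the discriminant of Hill's
equation \cite{MO}.

For $\mathrm{Im}\,\zeta>0$ we have $F_k=2\cosh\Theta$, where
$\Theta=\log\lambda_k-\frac12\log\mu_k$ has real part $\phi_k/2>0$. This
function extends continuously to $\zeta<0$. There we write
\[
\Theta=\tfrac12\phi_k+i\kappa_k,\qquad
\kappa_k(\zeta)=\arg\lambda_k(\zeta+i0).
\]
Where $|F_k|\ge2$ we have $\kappa_k\in\pi\Z$. Where $|F_k|<2$, the function
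$\Theta$ is analytic and purely imaginary, and the Cauchy--Riemann equations
show that $\kappa_k$ strictly increases with $|\zeta|$. The leading terms of
$\lambda_k$ at $0$ and $\infty$ are positive multiples of $\zeta^{-d_k^-}$ and
$\zeta^{d_k^+}$. So $\kappa_k$ grows monotonically from $-\pi d_k^-$ to
$\pi d_k^+$ as $\zeta$ goes from $0$ to $-\infty$.

\begin{defin}
Let $\mathcal J$ be the set of pairs $j=(k,m)$ with $1\le k\le r$, $m\in\Z$
and $-d_k^-<m<d_k^+$. The gap $\Gamma_j$ is the compact interval
$\{\zeta_k<0:\kappa_k=\pi m\}$. It is closed if it is a point, and open
otherwise. Its action is
\begin{equation}\label{action}
I_j=\frac{1}{\pi(\alpha_k,\alpha_k)}\int_{\Gamma_j}\phi_k(z)\,\frac{|dz|}{|z|}.
\end{equation}
\end{defin}

Thus $I_j\ge0$, with equality exactly when the gap is closed.

At a zero of $F_k\mp2$ of order $p$ the set $F_k^{-1}[-2,2]$ has $p$ branches,
and all of them must be real. So $p\le2$, and a double zero is a closed gap.
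If $T_k=\pm1$ at a point, then $F_k\mp2$ has a multiple zero there, because
$\det T_k=1$. Consequently {\em at the endpoints of an open gap $T_k$ is a
nontrivial Jordan block}.

The Cauchy--Riemann equations identify the Riesz measure of $U_k$ with the
measure $d\nu_k(\tau)=\pi^{-1}d\kappa_k(-\tau)$, of mass $d_k^++d_k^-$. Its
tails decay as powers of $\tau$, and
\begin{equation}\label{riesz}
U_k(z)=c_k^--d_k^-\log|z|+\int_0^\infty\log|1+\zeta_k/\tau|\,d\nu_k(\tau).
\end{equation}
Indeed, the difference of the two sides is harmonic on $\C^*$, and the mean of
its absolute value over a circle is $o(1)$ at $0$ and $O(\log|z|)$ at
$\infty$.

\begin{corollary}
Let $\Sigma\subset\C^*\times H$ be the spectral curve, consisting of the pairs
$(z,a)$ such that $a$ is conjugate to the semisimple part of $g(z)$. The map
$(z,a)\mapsto(\log|z|,\log|a|)$ is injective on the part of $\Sigma$ over the
upper half-plane.
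\end{corollary}

\pf The value $\log|a|$ determines $U_1(z)$. By (\ref{riesz}), $U_1$ is
strictly monotone on each upper half-circle, so $z$ is determined. By Theorem
\ref{harnack} the $|W|$ points over $z$ have different $\log|a|$. \eb

For plane curves, injectivity up to complex conjugation characterizes Harnack
curves \cite{MR}. For $SL_n$ the integral in (\ref{action}) is the area of a
hole in the amoeba of the curve $\det(g(z)-\lambda)=0$.

\section{Action variables}

Call a pair $(u,v)$ {\em full} if at least one of $u,v$ involves all $r+1$
simple reflections.

\subsection{Bounds for the parameters}

Fix reduced words in (\ref{param}). We say that a subset of $L^{u,v}_{>0}$ has
{\em bounded parameters} if $h$ stays in a compact set and the $t_i$ are
bounded above.

\begin{lemma}\label{bounds}
\begin{enumerate}
\item A subset of $L^{u,v}_{>0}$ on which $g(1)$ and $g(-1)$ are bounded has
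bounded parameters.
\item If the functions $U_k(\pm1)$ are bounded on a subset of $L^{u,v}_{>0}$,
then its elements are $H_{>0}$-conjugate to elements of a set with bounded
parameters.
\item If $(u,v)$ is full, every $g\in L^{u,v}_{>0}$ has nonconstant spectrum.
\end{enumerate}
\end{lemma}

\pf We construct a real representation $V$, a value $z_*=\pm1$ and a convex
cone $\mathcal K\subset V$ with the following properties. The cone is spanned
by weight vectors and is stable under $e_i,f_i$, $0\le i\le r$, taken at
$z=z_*$. The space of each nonzero weight is a line, and meets $\mathcal K$ in
a ray. In type $A$ take the vector representation and the positive orthant.

In other types take $V=\g$. The affine Dynkin diagram is a tree, so the signs
$\epsilon_k$ extend to an alternating assignment $\epsilon_0,\dots,\epsilon_r$.
Lusztig's canonical basis (see \cite{Ge}) provides real root vectors
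$E_\alpha$ such that for $1\le i\le r$
\begin{equation}\label{geck}
E_{\alpha_i}=\epsilon_ie_i,\qquad E_{-\alpha_i}=-\epsilon_if_i,
\end{equation}
and such that $[e_i,E_\alpha]$, respectively $[f_i,E_\alpha]$, is a positive
multiple of $E_{\alpha\pm\alpha_i}$ whenever $\alpha\pm\alpha_i$ is a root. By
invariance of the form, $(E_\alpha,E_{-\alpha})$ has sign
$(-1)^{\mathrm{ht}\,\alpha}$. Outside type $A$ the height of $\theta$ is odd.
So we can choose $z_*$ such that (\ref{geck}) holds for $i=0$ as well, up to
positive factors.

Let $\mathcal K$ be spanned by all $E_\alpha$ and by
$E^0_i=-\epsilon_i\alpha_i^\vee$, $0\le i\le r$. Then
$[e_i,E_{-\alpha_i}]$ and $[f_i,E_{\alpha_i}]$ are positive multiples of
$E^0_i$. Since the signs alternate, $[e_i,E^0_{i'}]$ and $[f_i,E^0_{i'}]$ are
nonnegative multiples of $E_{\pm\alpha_i}$. So $\mathcal K$ is stable under
$e_i,f_i$ for $i\ge1$. For $\alpha<0$ we have $[e_0,E_\alpha]=0$. For
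$\alpha>0$ a positive multiple of $E_\alpha$ is obtained from $E_\theta$ by
operators $\mathrm{ad}f_i$, $i\ge1$, and these commute with $\mathrm{ad}\,e_0$.
As $[e_0,E_\theta]\in\mathcal K$, we get $[e_0,E_\alpha]\in\mathcal K$. The
same argument applies to $f_0$.

Expand all exponentials in $g(z_*)^n$. Every term contributes nonnegatively to
each matrix entry between nonzero weights. In particular the diagonal entry of
$g(z_*)^n$ at $\gamma$ is at least $h^{n\gamma}$. This confines $h$ to a
compact set in both (1) and (2). Each generator, or its square, has a positive
entry between nonzero weights. This proves (1).

Let $\varrho$ be the spectral radius of $g(z_*)$ in $V$. Suppose that a
product of $p$ generators has a diagonal entry $c>0$ at a nonzero weight, and
that these generators occur in $g$ with parameters $t_{(1)},\dots,t_{(p)}$.
Select one generator from each factor of $g(z_*)^{pn}$ and let $n\to\infty$.
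We obtain
\[
c\,t_{(1)}\cdots t_{(p)}\,\min_\gamma h^{p\gamma}\le\varrho^p,
\]
where $\gamma$ runs over the weights of $V$. We apply this to three kinds of
products. The first is $e_if_i$. The second takes the highest vector to the
lowest one by a power of $e_0$, and returns by $e_1,\dots,e_r$. The third is
the analogous product of the $f_i$.

Let $X_i$ and $Y_i$ be the largest parameters of a factor $x_i$, respectively
$y_i$, or zero if there is no such factor. Let $\sum_{i=0}^rn_i\alpha_i=0$
with $n_0=1$. We find that
\[
X_iY_i,\qquad\prod_iX_i^{n_i},\qquad\prod_iY_i^{n_i}
\]
are bounded in terms of $\varrho$. So for a large $C$, depending only on the
bound for $\varrho$, the intervals $[Y_i/C,\,C/X_i]$ contain positive numbers
$\beta_i$ with $\prod\beta_i^{n_i}=1$. Conjugation by the element
$b\in H_{>0}$ with $b^{\alpha_i}=\beta_i$ proves (2).

Finally, replacing $g(z)$ by $g(sz)$, $s>0$, multiplies the two products by
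$s$ and $s^{-1}$. For a full pair one of them is nonzero, so $\varrho$ cannot
be independent of $s$. This proves (3). \eb

The order of the pole at $0$ of an element of $\Iw^+w\Iw^+$ in $V_k$ depends
only on $w$. A translation by a dominant coweight $\mu$ has length
$2\sum_k\langle\omega_k,\mu\rangle$, so the sum of these orders over $k$ is
$\ell(w)/2+O(1)$. The slope $d_k^-$ is the limit of $1/n$ times the order of
the pole of $g^n$, and the cell of $g^n$ depends only on the cell of $g$. The
same holds at infinity. Therefore {\em the slopes and the set $\mathcal J$ are
constant on $L^{u,v}_{>0}$}. They vanish if the pair is not full, because
proper parabolic subgroups of the affine Weyl group are finite. We also see
that for any product $g$ of generators
\begin{equation}\label{length}
2\sum_kd_k^-\le\#\{\mbox{factors }y_i\},\qquad
2\sum_kd_k^+\le\#\{\mbox{factors }x_i\}.
\end{equation}

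\subsection{Hamiltonian flows of the actions}

Let $(u,v)$ be full, $g\in L^{u,v}_{>0}$ and $j=(k,m)\in\mathcal J$. Choose a
circle $C_j$ around $\Gamma_j$ with diameter on the half-line $\zeta_k<0$,
such that $0<|\kappa_k-\pi m|<\pi$ at both ends of the diameter. For fixed $k$
we take these circles to bound disjoint closed discs.

By reflection in the bands, $\Theta-i\pi m$ continues from
$\mathrm{Im}\,\zeta_k>0$ to a single-valued function on the disc minus
$\Gamma_j$. Its values on the two sides of the gap are $\pm\phi_k/2$. Let
$\tilde\lambda_k$ be the corresponding continuation of $\lambda_k$. It is a
simple eigenvalue at each point of $C_j$. Since $\log\mu_k$ is holomorphic in
the disc,
\begin{equation}\label{contour}
I_j=\frac{1}{\pi(\alpha_k,\alpha_k)}\oint_{C_j}\log\tilde\lambda_k(z)\,\frac{dz}{z}.
\end{equation}
When $g$ is moved slightly within the cell, $\tilde\lambda_k$ moves
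analytically on $C_j$. It remains dominant at the top of the circle, hence on
the whole open upper half-circle. So $\kappa_k$ changes little at the two real
points of $C_j$, and (\ref{contour}) remains valid with the same circle. Thus
$I_j$ is real analytic on $L^{u,v}_{>0}$, including the points where the gap
is closed.

Put $\xi_j(z)=2(\alpha_k,\alpha_k)^{-1}\nabla\log\tilde\lambda_k$. This
function is holomorphic near $C_j$ and is equivariant under conjugation of
$g(z)$. For nonreal $z$ write $g(z)=\Psi a\Psi^{-1}$ with all
$|a^{\alpha_l}|>1$. Then, with $\omega_k^\vee$ the fundamental coweight,
\begin{equation}\label{xi}
\xi_j=\Ad_\Psi\,\omega_k^\vee\quad(\mathrm{Im}\,\zeta_k>0),\qquad
\xi_j=\Ad_\Psi\,s_k\omega_k^\vee\quad(\mathrm{Im}\,\zeta_k<0).
\end{equation}
By (\ref{ham}), the Hamiltonian $\sum\varphi_jI_j$, $\varphi_j\in\R$,
generates the Lax equation
\[
\dot g=[M,g],\qquad
M(z)=\sum_j\frac{\varphi_j}{2\pi}\oint_{C_j}R(z,z')\xi_j(z')\,\frac{dz'}{z'} .
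\]
It preserves the spectrum. So the $I_j$ Poisson commute, and the circles can
be kept fixed along a trajectory $g_s$.

The function $M$ is holomorphic on the Riemann sphere off the circles. It
continues analytically across $C_j$ from each side, and
$M^{\rm out}-M^{\rm in}=i\varphi_j\xi_j$. Define $K_s(z)\in G$ by
$\partial_sK_s=M(g_s)K_s$ and $K_0=1$. Then $g_s=K_sgK_s^{-1}$, and
equivariance of $\xi_j$ gives
\begin{equation}\label{jump}
K_s^{\rm out}=K_s^{\rm in}\exp(is\varphi_j\xi_j)\quad\mbox{on }C_j,
\end{equation}
with $\xi_j$ taken at the initial loop $g$. By (\ref{Rends}),
\begin{equation}\label{Kends}
K_s(0)\in H_{>0}N^+,\qquad K_s(\infty)\in B^- .
\end{equation}
Here we used that the Cartan component of $M(0)$ is real. Indeed, it is $-1/2$
times the gradient of the Hamiltonian with respect to left multiplication by
$H_{>0}$.

\begin{lemma}\label{complete}
These flows are complete on $L^{u,v}_{>0}$.
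\end{lemma}

\pf The gradient $\xi_j(z)$ is linear in a spectral projector of $g(z)$. This
projector is a polynomial in $g(z)$ whose coefficients depend only on the
spectrum. So along a trajectory and all its $H_{>0}$-conjugates we have a
bound $\|\dot g\|\le C(1+\|g\|)^p$ in a finite dimensional space of matrix
Laurent polynomials. By Lemma \ref{bounds}(2), each point of the trajectory is
conjugate into a fixed bounded set. Solutions starting there stay bounded for
a fixed time.

Suppose that the trajectory ends at a finite time $s_*$. After a conjugation,
$g_s$ is bounded near $s_*$, and so is $M$. Then $K_s$ converges as
$s\to s_*$, uniformly near $z=0$ and $z=\infty$. By (\ref{Kends}), $g_s$
converges to an element of $L^{u,v}$. The parameters of $g_s$ are bounded by
Lemma \ref{bounds}(1). None of them accumulates at zero, since the limit would
then lie in a smaller cell. So $g_s$ stays in a compact subset of
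$L^{u,v}_{>0}$, a contradiction. \eb

\subsection{The torus action}

\begin{theorem}\label{torus}
Let $(u,v)$ be full and let $S$ be any symplectic leaf of $X^{u,v}$.
\begin{enumerate}
\item The functions $I_j$ generate a real analytic Hamiltonian action of
$(\R/2\pi\Z)^{\mathcal J}$ on $S$ which preserves the spectrum.
\item The stabilizer of a point is the product of the circles corresponding to
its closed gaps.
\item Each set $\{I_j=0\}$ is empty or is a submanifold of codimension two in
$S$. In particular the action is effective.
\end{enumerate}
\end{theorem}

\pf (1) Take the flow of one $I_j$ for time $2\pi$. By (\ref{xi}), the jump in
(\ref{jump}) is a central element. So $K_{2\pi}^{\rm out}$ extends
holomorphically to the sphere and is constant. By (\ref{Kends}) it lies in
$H_{>0}$, and therefore acts trivially on $X^{u,v}$.

\medskip
(2) If $\Gamma_j$ is closed, then $I_j$ has a minimum, and the $j$-th circle
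fixes the point. Conversely, let $(\varphi_j)$ fix the class of $g$. We claim:
\begin{equation}\label{claim}
\mbox{if $T_k$ is a nontrivial Jordan block at a point of $\Gamma_j$, then }
e^{i\varphi_j}=1 .
\end{equation}
By Section \ref{bands} this applies to every open gap, and so it proves (2).

Multiply $K_1$ on the left by a constant in $H_{>0}$, so that the resulting
$K(z)$ commutes with $g(z)$. For nonreal $z$ we then have
$K=\Psi b\Psi^{-1}$, where $b(z)\in H$ is holomorphic off the circles. By
(\ref{xi}) and (\ref{jump}), the jumps of $b$ have modulus one. Hence the
spectral radius of $K(z)$ in $V_l$ is the same for all local analytic
continuations of $K$. Its logarithm is a subharmonic function on the whole
sphere, so it is constant. This holds for all $l$, so $\log|b(z)|$ stays in
one $W$-orbit. Therefore $b$ is locally constant.

Follow $b^{\alpha_k}$ in the quadrant
$\mathrm{Re}\,\zeta_k<0<\mathrm{Im}\,\zeta_k$. Near $z=0$ it is positive,
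because $K(0)$ has positive eigenvalues. The circles which meet the quadrant
belong to nodes $k'$ with $\epsilon_{k'}=\epsilon_k$. Crossing a circle with
$k'\ne k$ does not change $b^{\alpha_k}$, and entering $C_j$ multiplies it by
$e^{-i\varphi_j}$. Inside $C_j$ the constant $b^{\alpha_k}$ is the ratio of
the eigenvalues of $K$ on $\Pi_k$. An operator which commutes with a
nontrivial Jordan block has equal eigenvalues, so this ratio is $1$. Thus
$e^{i\varphi_j}$ is positive, which proves (\ref{claim}).

\medskip
(3) Suppose that $\Gamma_j=\{z_0\}$. The whole $j$-th circle fixes the point,
so (\ref{claim}) shows that $T_k(z_0)=\pm1$. Let $\tilde S$ be the preimage of
$S$ in the cell. For $(g',z)\in\tilde S\times\R$ near $(g,z_0)$ let
$Q(g',z)\in\mathfrak{sl}_2(\R)$ be the traceless part of $g'(z)$ on its plane
$\Pi_k$, in a real analytic frame. By what was just proved and by Section
\ref{bands}, the $j$-th gap of $g'$ is closed exactly when $Q(g',z)=0$ for
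some $z$ near $z_0$. It suffices to show that $Q$ is a submersion at $(g,z_0)$
and that $A=\partial_zQ(g,z_0)$ is nonzero.

The zero of $F_k\mp2$ at $z_0$ has order exactly two, so $\det A\ne0$. Let $P$
be the spectral projector onto $\Pi_k(z_0)$. Since $g(z_0)$ is scalar on this
plane, the variation of $Q$ under $\delta g$ is the traceless part of
$P\,\delta g(z_0)P$.

Let $\xi\in\g$ commute with $g(z_0)$. The covector with
$\nabla=\nabla'=\xi$ at $z'=z_0$ vanishes on the $H$-orbit of $g$. So its
Hamiltonian vector $\delta g(z)=[R(z,z_0)\xi,g(z)]$ lies in the complexified
tangent space of $\tilde S$. At $z=z_0$ it equals
$z_0[\xi,\partial_zg(z_0)]$ plus a commutator with $g(z_0)$. Hence
\[
\delta Q=z_0\,[\xi|_{\Pi_k},A].
\]
Now $\phi_{k'}(z_0)$ can vanish only if $\epsilon_{k'}=\epsilon_k$, and such
nodes are pairwise nonadjacent. So the centralizer of the semisimple part of
$g(z_0)$ is the sum of a Cartan subalgebra and commuting copies of
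$\mathfrak{sl}_2$, one of which belongs to the node $k$. This copy acts on
$\Pi_k$ by the standard representation, and the other copies act trivially.
Since $T_k(z_0)=\pm1$, the unipotent part of $g(z_0)$ has no component in this
copy. So $\xi$ can be any element of it. As $\det A\ne0$, the element $A$ and
the commutators with $A$ span $\mathfrak{sl}_2$. Thus $Q$ is a submersion.

It follows that all gaps are open at a generic point of $S$. By (2) its
stabilizer is trivial. \eb

\section{Global action-angle variables}

An element $u$ of the affine Weyl group is {\em straight} if
$\ell(u^n)=n\ell(u)$ for all $n\ge1$. Translations are straight, and so are
Coxeter elements \cite{Sp}. A straight element other than $e$ has infinite
order, so it involves all simple reflections. In this section $u$ and $v$ are
straight and not both equal to $e$, and $S$ is a symplectic leaf of $X^{u,v}$.

\subsection{Casimir functions}

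\begin{lemma}\label{casimir}
We have $2\sum_kd_k^-=\ell(u)$ and $2\sum_kd_k^+=\ell(v)$. Let $n=|W|$. The
characteristic polynomial of $z^{\mp nd_k^\pm}g(z)^n$ in $V_k$ has a limit as
$z^{\pm1}\to\infty$. This limit has a nonzero root and is constant on $S$. In
particular the numbers $c_k^\pm$ in {\rm(\ref{slopes})} are constant on $S$.
\end{lemma}

\pf We consider $z=0$; the point $\infty$ is treated in the same way. Let
$\mathcal U\subset\Iw^+$ be given by $b(0)\in N^+$. Then
$g\in\mathcal U\dot u\,\mathcal U$ for a unique representative $\dot u$ of
$u$. Write $\dot u^n=h_1z^\mu$, with $h_1\in H$ and $\mu$ in the coroot
lattice. By straightness $g^{np}\in\mathcal U\,h_1^pz^{p\mu}\,\mathcal U$ for
all $p\ge1$. Hence $-nd_k^-$ is the minimum of $\langle\gamma,\mu\rangle$ over
the weights of $V_k$, and $2n\sum_kd_k^-=\ell(u^n)=n\ell(u)$.

The loop $g^{np}$ is conjugate to $b(z)h_1^pz^{p\mu}$ with $b\in\mathcal U$.
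So the trace of $z^{npd_k^-}g^{np}$ tends to $\sum h_1^{p\gamma}$, where the
sum is over the weights attaining the minimum, with multiplicities. These
power sums determine the limit polynomial. Thus it has a nonzero root and
depends only on $\dot u^n$.

An $H_{>0}$-invariant function on the cell is locally a function of finitely
many values of $g$. By (\ref{ham}) and (\ref{Rends}), its Hamiltonian vector
field is $Ag-gA'$ with $A,A'$ in the Lie algebra of $\Iw^+$. Invariance means
that $A(0)$ and $A'(0)$ have the same Cartan component. So the flow changes
$\dot u$ only by $H$-conjugation, which does not change $\dot u^n$. \eb

\subsection{Properness of the action map}

\begin{proposition}\label{proper}
The function $\sum_jI_j$ is proper on $S$.
\end{proposition}

\pf We first bound the spectrum in terms of the actions. Constants $C$ depend
only on $S$. Let $\bar U_k(\sigma)$ be the mean of $U_k$ over $|z|=e^\sigma$.
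It is convex, with derivative $\kappa_k(-e^\sigma)/\pi$. The functions
$\log|1\pm e^\sigma|-\max(\sigma,0)$ are integrable on $\R$. So (\ref{riesz})
gives
\begin{equation}\label{means}
\int_\R|U_k(\pm e^\sigma)-\bar U_k(\sigma)|\,d\sigma\le C,\qquad
U_k(z)\le\bar U_k(\log|z|)+C .
\end{equation}
Let $U^0_k(\sigma)=\max(c_k^++d_k^+\sigma,\ c_k^--d_k^-\sigma)$. By Lemma
\ref{casimir} this function is the same for all points of $S$. The difference
$O_k=\bar U_k-U_k^0$ is nonnegative, integrable and uniformly Lipschitz.

Let $J_k$ be the interval on which $-d_k^-<\bar U_k'<d_k^+$. Outside $J_k$ we
have $O_k=0$, so $\sum_la_{lk}O_l\le0$ there. The piecewise linear function
$\sum_la_{lk}U_l^0$ is asymptotic at both ends to the mean of $\phi_k\ge0$, so
it is nonnegative outside a fixed compact set. Using (\ref{means}), we get
\begin{eqnarray*}
\sum_la_{lk}\int_\R O_l\,d\sigma
&\le&\int_{J_k}\sum_la_{lk}\bar U_l\,d\sigma+C
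\ \le\ \int_{J_k}\phi_k(-\epsilon_ke^\sigma)\,d\sigma+C\\
&=&\pi(\alpha_k,\alpha_k)\sum_mI_{(k,m)}+C .
\end{eqnarray*}
Since the inverse Cartan matrix is positive, bounded actions imply bounded
integrals of all $O_l$. By the Lipschitz property the $O_l$ are then bounded.
By (\ref{means}) so are the nonnegative numbers $U_l(\pm1)$.

Now take a sequence in $S$ with bounded actions. By Lemma \ref{bounds}(2) a
subsequence has representatives whose parameters converge in
$H_{>0}\times\R_{\ge0}^{\ell(u)+\ell(v)}$. The limit polynomials of Lemma
\ref{casimir} are constant along the sequence, so the limit loop has the same
slopes. If a parameter tended to zero, (\ref{length}) would contradict the
first statement of that lemma. So the subsequence converges in $X^{u,v}$, and
$S$ is closed there. \eb

\subsection{Birkhoff coordinates}

\begin{theorem}\label{main}
Let $u,v$ be straight and not both equal to $e$, and let $S$ be any symplectic
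leaf of $X^{u,v}$. Then $\dim S=2N$, where
\[
N=|\mathcal J|=\sum_{k=1}^r\#\{m\in\Z:\ -d_k^-<m<d_k^+\}.
\]
There is a real analytic diffeomorphism
$(p_j,q_j)_{j\in\mathcal J}:S\to\R^{2N}$ such that the symplectic form is
$\sum dp_j\wedge dq_j$ and
\[
I_j=\tfrac12(p_j^2+q_j^2).
\]
Every characteristic Hamiltonian is a function of $I_j$, $j\in\mathcal J$.
\end{theorem}

\pf Choose positive numbers $\varphi_j$ which are linearly independent over
$\mathbb Q$. By Proposition \ref{proper}, $\sum\varphi_jI_j$ attains its
minimum on $S$, so the torus has a fixed point $o$. By Theorem \ref{torus}(2)
the fixed set is $\{I_j=0\mbox{ for all }j\}$. It is a compact symplectic
submanifold of the affine space $S$, whose symplectic form $\omega$ is exact.
By Stokes' theorem it is finite.

Decompose $T_oS$ into invariant symplectic planes. Each plane is moved by some
circle, because $o$ is isolated. By Theorem \ref{torus}(3) each circle moves
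exactly one plane, and the representation is faithful. Hence the planes
correspond bijectively to the circles, and the weights are $\pm1$. So
$\dim S=2N$. As $I_j\ge0$, there are linear canonical coordinates on $T_oS$ in
which the quadratic part of $I_j$ is $(p_j^2+q_j^2)/2$.

It remains to globalize this normal form; compare \cite{KT}. Average a linear
primitive of $\omega$ over the torus, and let $Z$ be the dual vector field. It
is real analytic and invariant, and $\mathcal L_Z\omega=\omega$. Therefore
$ZI_j-I_j$ is constant, and evaluation at $o$ gives $ZI_j=I_j$. The field $Z$
vanishes at $o$. Its linear part there is $\frac12\mathrm{Id}$ plus a
Hamiltonian operator commuting with the torus. Subtracting from $Z$ a linear
combination of the Hamiltonian vector fields of the $I_j$, we make the linear
part equal to $\frac12\mathrm{Id}$ and keep all the other properties.

Since $\sum I_j$ is proper and $Z\sum I_j=\sum I_j$, the field $Z$ is
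complete, and each trajectory converges in negative time to a fixed point of
the torus. The basins of these points are open and $S$ is connected. So $o$ is
the only one.

By Poincar\'e's linearization theorem \cite{Ar}, there is an analytic chart at
$o$, with identity differential, in which $Z$ is one half of the Euler field.
The flow of $Z$ extends it to an analytic diffeomorphism $T_oS\to S$. The
pull-backs of $\omega$ and $I_j$ are smooth and homogeneous of degree two.
Hence they coincide with their leading terms at $o$.

Finally, the level sets of $(I_j)$ are now seen to be single orbits of the
torus, and the torus preserves the spectrum. \eb

\begin{corollary}
The actions identify the set of spectra of the points of $S$ with the orthant
$\R_{\ge0}^N$. Each isospectral set in $S$ is one torus, whose dimension is
the number of open gaps. Exactly one point of $S$ has all gaps closed. The
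flows of all differentiable characteristic Hamiltonians are complete, and are
linear in the angles $\arg(p_j+iq_j)$.
\end{corollary}

\begin{rem}\rm
If $u,v$ are translations other than $e$, all slopes are positive integers,
and $N=\frac12(\ell(u)+\ell(v))-r$. If $u,v$ are Coxeter elements, then
$N\ge r$ because $(k,0)\in\mathcal J$ for all $k$. On the other hand
$\dim X^{u,v}=2r+2$, and $c_k^+$ is a Casimir function which changes under
$g(z)\mapsto g(sz)$. So $N=r$. This is the periodic relativistic Toda lattice
of \cite{W1}, with one gap for each node of the Dynkin diagram.
\end{rem}

\section{Conclusion}

The band structure of Hill's equation and the Harnack property of dimer curves
have a common generalization to all simple Lie groups. It makes the totally
positive characteristic systems of straight pairs globally equivalent to
oscillators.

Three cases are left open. For pairs which are not straight we obtained the
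torus action, but not a global normal form. We did not treat twisted loop
groups. We also did not treat the extended affine Weyl group, which in type
$A$ is needed to reach all Newton polygons \cite{FM}. It would be interesting
to compare the Bohr--Sommerfeld conditions for the actions (\ref{action}) with
the spectra of the corresponding quantum systems.

\section{Appendix. Cells in the finite dimensional group}

Here we answer the question of \cite{R} for cells $G^{u,v}_{>0}$ such that
both $u,v\in W$ involve all simple reflections. We do not divide by $H_{>0}$.
Let $\mathcal Y$ be the set of pairs
$(b_-,b_+)\in G^{u,e}_{>0}\times G^{e,v}_{>0}$ with a common Cartan component
$a$ satisfying $a^{\alpha_k}>1$ for all $k$. In the logarithms of the
parameters (\ref{param}) of $b_\pm$ it is an open convex cone.

\begin{theorem}
There is a real analytic diffeomorphism $G^{u,v}_{>0}\to\mathcal Y$ such that
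$g$ is conjugate to $a$ and the flow of $\log a^\gamma$ becomes the
translation
\[
(b_-,b_+)\mapsto(c^{-1}b_-c,\ c\,b_+c^{-1}),\qquad c=\exp(s\gamma/2).
\]
The symplectic leaves become sections of $\mathcal Y$ by affine subspaces.
\end{theorem}

\pf Some power of $g\in G^{u,v}_{>0}$ lies in $G_{>0}$. By Lusztig's results
on eigenvalues and fixed flags \cite{L1}, $g$ is conjugate to a unique $a$
with $|a^{\alpha_k}|>1$, and there are unique $n_\pm\in N^\pm_{>0}$ with
\[
n_-^{-1}gn_-\in aN^+,\qquad n_+gn_+^{-1}\in N^-a .
\]
These two elements are Gauss components of $gn_-\in G^{w_0,v}_{>0}$ and
$n_+g\in G^{u,w_0}_{>0}$. So they lie in $G^{e,v}_{>0}$ and $G^{u,e}_{>0}$.
Choose the unique $h\in H_{>0}$ with $hn_+n_-h=m_-m_+$, $m_\pm\in N^\pm$, and
define $(b_-,b_+)\in\mathcal Y$ by
\begin{equation}\label{fin}
g=(n_-h)\,b_+\,(n_-h)^{-1}=(hn_+)^{-1}\,b_-\,(hn_+).
\end{equation}
Then $m_+b_+m_+^{-1}=m_-^{-1}b_-m_-$ lies in $B^+\cap B^-$, so it equals $a$.
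This determines $m_+=\lim a^{-n}b_+^n$ and $m_-=\lim b_-^na^{-n}$.

Conversely, for any point of $\mathcal Y$ these limits exist and belong to
$N^\pm_{>0}$. Then $m_-m_+\in G_{>0}$ has a unique expression $hn_+n_-h$ with
$h\in H_{>0}$ and $n_\pm\in N^\pm_{>0}$. The two formulas in (\ref{fin}) agree
and define a real point of $G^{u,v}$. Since $\mathcal Y$ is connected and
$G^{u,v}_{>0}$ is open and closed in $G^{u,v}(\R)$, this point is positive. We
have obtained an analytic inverse map.

Put $\Psi=n_-hm_+^{-1}$, so that $g=\Psi a\Psi^{-1}$. Mark by primes the data
of the translated point. Then $m'_-m'_+=c^{-1}m_-c^2m_+c^{-1}$. By (\ref{fin}),
$g'=K_\pm gK_\pm^{-1}$ with
\[
K_-=n'_-h'\,c\,(n_-h)^{-1}\in B^-,\qquad K_+=(h'n'_+)^{-1}c^{-1}hn_+\in B^+ .
\]
Their Cartan components are mutually inverse, and
$K_+^{-1}K_-=\Psi c^2\Psi^{-1}=\exp(s\nabla\log a^\gamma)$. This is the
solution of the equations of motion by factorization \cite{STS}.

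The Casimir functions of the cell are
$\D_{\delta,\omega}\,\D_{\delta,\omega}'$ for the weights with
$u\omega=v\omega=\delta$ \cite{KZ,R}. Here $\D_{\delta,\omega}(g)$ is the
value of $\omega$ on the Cartan component of $\bar u^{-1}g$, and
$\D'_{\delta,\omega}(g)$ is the value of $\delta$ on the Cartan component of
$g\,\overline{v^{-1}}$. By (\ref{fin}) these equal
$h^{\omega-\delta}\D_{\delta,\omega}(b_-)$ and
$h^{\delta-\omega}\D'_{\delta,\omega}(b_+)$. Their product is therefore a
monomial in the parameters of $b_\pm$. Its level sets are convex, which proves
the last statement. \eb

\end{document}
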